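\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\Gsc}{G^{\rm sc}}
\newcommand{\Treg}{T^{\rm reg}}
\newcommand{\Skel}{\operatorname{Skel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
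\newcommand{\divi}{\operatorname{div}}

\title{Character Varieties of Closed Surfaces\\ Are Log Calabi--Yau with Spherical Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the character variety, twisted or not, of a closed surface of genus at least two with values in a connected reductive group, and let $d$ be its complex dimension. We prove that $X$ has a log canonical, log Calabi--Yau compactification, and that its boundary complex is homotopy equivalent to the sphere $S^{d-1}$. For these surfaces this settles the homotopy type conjecture of Katzarkov, Noll, Pandit and Simpson, also called the weak geometric $P=W$ conjecture. We cut the surface and keep a framing along the cut. This produces a torus which covers $X$ birationally, compatibly with volume forms and with Galois group the Weyl group. We compute the action of this group on monomial valuations and conclude with the minimal model program.
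\end{abstract}

\section{Introduction}

This paper describes the character variety of a closed surface at infinity. We show that it is log Calabi--Yau and that its boundary is combinatorially a sphere. Both facts can be read off a single torus. To find this torus we cut the surface, remember a framing along the cut, and take invariants only after gluing, which resembles the gluing of stated and internal skein algebras in \cite{Haioun}.

\subsection*{Character varieties at infinity}
Let $G$ be a connected complex reductive group, $\Gsc$ the simply connected cover of its derived group and $\zeta$ a central element of $\Gsc$. The character variety $X$ of genus $g$ parametrises $2g$-tuples in $G$ whose product of commutators is $\zeta$, up to conjugation, see Definition~\ref{defX}. For $G={\rm GL}_n$ and $\zeta=1$ it is the singular moduli space of local systems of rank $n$. For $G={\rm GL}_n$ and $\zeta$ of order $n$ it is the smooth twisted character variety of \cite{HRV}.

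Compactify $X$, or a resolution of $X$, by a simple normal crossings divisor $D$. The dual complex $\Dc(D)$ has a vertex for each component of $D$ and a simplex for each stratum. Its homotopy type depends only on $X$, see \cite{Payne}, and is called the boundary complex of $X$. The geometric $P=W$ conjecture of \cite{KNPS} and \cite{Simpson} identifies it with the sphere at infinity of the Hitchin base. In particular it predicts that \emph{the boundary complex is homotopy equivalent to $S^{d-1}$}, where $d=\dim_\C X$. This prediction is known as the homotopy type conjecture. A companion conjecture, see \cite{MMS,Whang}, is that \emph{$X$ has a log Calabi--Yau compactification}.

Most earlier results need punctures, small rank or genus one. Simpson \cite{Simpson} proved the homotopy type conjecture for ${\rm SL}_2$ on punctured spheres. Su \cite{Su}, building on \cite{Mellit}, proved it for very generic ${\rm GL}_n$-character varieties, which have a puncture with regular semisimple monodromy. Whang \cite{Whang} constructed compactifications with trivial log canonical class for ${\rm SL}_2$ on surfaces with boundary, and Kim \cite{Kim} recently studied compactifications for ${\rm SL}_3$ through skein algebras. For closed surfaces, Mauri, Mazzon and Stevenson \cite{MMS} treated ${\rm GL}_n$ and ${\rm SL}_n$ in genus one, and obtained rational homology spheres in higher genus. The sphere for ${\rm SL}_2$ is obtained in \cite{AFF} from measured laminations. To our knowledge, both conjectures were open in higher rank for closed surfaces of genus at least two.

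\subsection*{Stated and internal skein algebras}
At $q=1$ the skein algebra of a surface is the algebra of functions on its character variety. It cannot be recovered from the skein algebras of the pieces of the surface. The remedy in \cite{Haioun} is to attach to a cut surface its stated skein algebra, shown there to be the internal skein algebra of \cite{BBJ}. This algebra carries an action of the group for each boundary edge, and gluing consists of taking invariants in a tensor product.

Our cutting resembles the classical limit of this principle. There the internal skein algebra is the algebra of functions on framed local systems, and a stated arc is a matrix coefficient of a holonomy. With a framing, the Gauss decomposition of the boundary holonomy makes sense. It is meaningless up to conjugation, and all our constructions rest on it.

\subsection*{The chart}
Let $T\subseteq G$ be a maximal torus and $W$ the Weyl group. We cut off one handle. We find an open torus in the framed variety of the remaining surface, and glue the handle back using eigenvalues $a\in T$ and a twist $t\in T$. Let $\Omega$ be the top power of the Goldman form.

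\begin{Theorem}[Theorems~\ref{thmChart} and~\ref{thmSkeleton}]
For $g\geq 2$ there is a torus $S$ and a dominant rational map $T\times S\times T\dashrightarrow X$ which is generically Galois with group $W$ and pulls $\Omega$ back to an invariant volume form. The action of $W$ on the monomial valuations of this torus is topologically conjugate to the linear action which is standard on the two factors $T$ and trivial on $S$.
\end{Theorem}

The chart is in the spirit of the Fock--Goncharov coordinates \cite{FG}, and its open torus is a cell of the kind used in \cite{Deodhar,Mellit}. Birational Weyl group actions on framed local systems are studied in \cite{GS}. Writing a reflection by means of a $\Gm$-action is an idea from geometric crystals~\cite{BK}. Computing a dual complex from the essential skeleton of a finite quotient of a torus is the method of \cite{MMS} in genus one. There the Weyl group acts by group automorphisms. Here it acts only birationally, and the main point is to control this action.

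\subsection*{Compactifications}
The chart also shows that $X$ has log Kodaira dimension zero. The minimal model program then carries the information from valuations to compactifications.

\begin{Theorem}[Theorem~\ref{thmMain}]
Let $g\geq 2$, and let $G$ and $\zeta$ be arbitrary. Then $X$ is the complement of a reduced divisor $\overline D$ in a normal projective variety $\overline X$, with $(\overline X,\overline D)$ log canonical and $K_{\overline X}+\overline D\sim 0$. The boundary complex of $X$ is homotopy equivalent to $S^{d-1}$.
\end{Theorem}

The full geometric $P=W$ conjecture also asks for a compatibility with the Hitchin map. We do not prove this compatibility.

\section{Preliminaries}
We fix our conventions on character varieties, recall what we need about logarithmic forms and valuations, and apply this to the Goldman form. All varieties are complex and reduced.

Throughout, $G$ is a non-trivial connected reductive group of rank $r$. We choose two opposite Borel subgroups $TN_+$ and $TN_-$, and write $F_+$, $F_-$ for the corresponding points of the flag variety. We identify $N_\pm$ with their lifts to $\Gsc$, whose maximal torus is $T^{\rm sc}$. The open set of elements of $T$ whose centraliser in $G$ equals $T$ is denoted by $\Treg$.

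\subsection{Character varieties and excision}
Let $\Sigma$ be a closed oriented surface of genus $g=h+1\geq 2$. We cut it into a one-holed torus and a one-holed surface of genus $h$, each with a framing at one boundary edge. Their internal skein algebras at $q=1$ are $\Oc(G^2)$ and $\Oc(G^{2h})$. The commutator $[A,B]=ABA^{-1}B^{-1}$ lifts canonically to a morphism $G^2\to \Gsc$, and we always mean this lift. It is surjective by \cite{Ree}.

\begin{Definition}\label{defX}
For $z=(A_1,B_1,\dots,A_h,B_h)\in G^{2h}$, the boundary holonomy is
\[
\mu(z):=\zeta\,[A_h,B_h]\cdots[A_1,B_1]\in\Gsc .
\]
The representation variety is the gluing
\[
R:=\{(A,B,z)\in G^2\times G^{2h}\mid [A,B]=\mu(z)\}.
\]
The character variety $X$ is the normalisation of $R/\!\!/G=\operatorname{Spec}\Oc(R)^G$.
\end{Definition}

Every component of $\operatorname{Hom}(\pi_1\Sigma,G)$ is of the form $R$. In the two examples of the introduction $R/\!\!/G$ is already normal, see \cite{SimpsonII,HRV}. We use the following classical facts.

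\begin{Proposition}\label{propFacts}\
\begin{enumerate}
\item[$(1)$] The variety $R$ is irreducible {\rm\cite{Li}}, and the projection $R\to G^2$ is surjective.
\item[$(2)$] The points with closed orbit and stabiliser $Z(G)$ form a dense open subset of $R$. Its quotient is a smooth open subset of $X$, of dimension $d=2m=(2g-2)\dim G+2\dim Z(G)$, on which the Goldman form $\omega$ is symplectic {\rm\cite{Goldman84}}.
\item[$(3)$] The inverse of $\omega$ extends to a Poisson bracket on $\Oc(R)^G$ {\rm\cite{AKM}}, and hence on $\Oc(X)$ {\rm\cite{Kaledin}}.
\end{enumerate}
\end{Proposition}

\begin{Remark}
Irreducibility for every $\zeta$ can also be checked by counting points. The variety $R$ is the image of the product of $(Z(G)^\circ)^{2g}$ with the corresponding variety for $\Gsc$, so one may assume $G=\Gsc$. All components then have dimension at least $(2g-1)\dim G$. The sum of $\chi(1)^{-2}$ over the non-trivial irreducible characters of $G(\mathbb F_q)$ tends to $0$ as $q\to\infty$, by \cite{LS}. The formula of Frobenius therefore gives $(1+o(1))\,q^{(2g-1)\dim G}$ points, and one concludes by the Lang--Weil estimate.
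\end{Remark}

\subsection{Logarithmic forms and skeleta}
A regular form on a smooth irreducible variety $V$ is \emph{logarithmic} if it has logarithmic poles on one, equivalently every, simple normal crossings compactification. This can be checked at the generic points of the boundary. So a regular form is logarithmic as soon as it is a linear combination of products of forms $\dlog f$ with $f\in\C(V)^\times$. Logarithmic $0$-forms are constant. By the K\"unneth formula, the logarithmic forms on $V\times \Gm^k$ are the sums
\begin{equation}\label{eqKunneth}
\sum_{I\subseteq\{1,\dots,k\}} \beta_I\wedge\bigwedge_{i\in I}\dlog x_i,\qquad \beta_I\ \text{logarithmic on }V.
\end{equation}
In particular, the restriction of such a form to $V\times\{c\}$ does not depend on $c$. We write $\vol_{\mathbb T}$ for a non-zero invariant volume form on a torus $\mathbb T$.

Let $K$ be the function field of a variety and $\Omega$ a non-zero rational form of top degree. Let $P$ be a prime divisor on a normal model of $K$. If $P'$ is a prime divisor above $P$ in a finite extension, with ramification index $e$, then
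\begin{equation}\label{eqHurwitz}
\ord_{P'}\Omega+1=e\,(\ord_P\Omega+1).
\end{equation}

\begin{Definition}
A valuation of $K$ is \emph{polar} if it is of the form $c\cdot\ord_P$, with $c\in\Q_{\geq0}$ and $\ord_P\Omega=-1$. The \emph{skeleton} $\Skel(K,\Omega)$ is the closure of the set of polar valuations in the space of real valuations of $K$ trivial on $\C$, for the topology of pointwise convergence. Its \emph{link} is the quotient of $\Skel(K,\Omega)\smallsetminus\{0\}$ by $\R_{>0}$.
\end{Definition}

The link is Hausdorff, since two non-proportional valuations are already non-proportional on finitely many functions. By \eqref{eqHurwitz}, a valuation of a finite extension is polar if and only if its restriction is. For the terminology of pairs we refer to \cite{KM}.

\begin{Proposition}[see \cite{dFKX,NX,MMS}]\label{propDlt}
Let $(Y,D)$ be a projective dlt pair with $D$ reduced, and suppose that $\divi\Omega=-D$. Then the link of $\Skel(\C(Y),\Omega)$ is homeomorphic to $\Dc(D)$.
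\end{Proposition}

Indeed $\ord_P\Omega+1$ is the log discrepancy of $P$. For a dlt pair it vanishes exactly on the divisorial valuations which are monomial in the equations of $D$ at the generic point of a stratum. The monomial valuations with real weights form the cone over $\Dc(D)$.

\begin{Example}\label{exTorus}
The skeleton of $(\C(\mathbb T),\vol_{\mathbb T})$ is the space of real cocharacters of $\mathbb T$. The cocharacter $\xi$ gives the monomial valuation $\sum c_\chi\chi\mapsto\min\{\langle\chi,\xi\rangle\mid c_\chi\neq0\}$. The polar valuations are the rational points. In particular there are countably many of them, and the same holds in any finite extension of $\C(\mathbb T)$.
\end{Example}

\begin{Proposition}\label{propInvariant}
Suppose that $(K,\Omega)$ has countably many polar valuations, and that a torus $\mathbb T$ acts birationally on a model of $K$ preserving $\Omega$. Let $v$ be polar, and let $f_1,\dots,f_k\in K$ be semi-invariants of distinct weights. Then $v(\sum f_i)=\min v(f_i)$. Consequently a polar valuation is determined by its values on semi-invariants.
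\end{Proposition}

\begin{proof}
The group $\mathbb T(\C)$ permutes the polar valuations. The stabiliser $\Gamma$ of $v$ thus has countable index, so it is Zariski dense. The weights of the $f_i$ are then linearly independent functions on $\Gamma$, and each $f_i$ is a $\C$-linear combination of $\Gamma$-translates of $\sum f_j$. Hence $v(f_i)\geq v(\sum f_j)$, which gives the formula. By Rosenlicht's theorem, $K$ is generated over $K^{\mathbb T}$ by semi-invariants. So every element of $K$ is a quotient of two such sums.
\end{proof}

\subsection{The Goldman form}
A point of $R$ gives an honest representation of $\pi_1\Sigma$ in $G/Z(G)\times G/[G,G]$, a group isogenous to $G$. We embed this group in some ${\rm SL}_N$ and define $\omega$ using the trace form, which is non-degenerate. We set $\Omega:=\omega^m$.

Let $V$ be smooth and irreducible. A morphism $V\to R$ gives a homomorphism $\rho\colon\pi_1\Sigma\to{\rm SL}_N(\Oc(V))$. Goldman's cup product formula reads
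\[
\omega_V=\langle\rho^*c,[\Sigma]\rangle,\qquad c(\gamma,\gamma')=\tr\big(\gamma^{-1}d\gamma\wedge d\gamma'\,\gamma'^{-1}\big),
\]
where $c$ is a group $2$-cocycle with values in $2$-forms. This defines a regular form on all of $V$, compatible with pullbacks. It is the pullback of $\omega$ over the open set of Proposition~\ref{propFacts}(2). The next statement is the $K_2$-property of the Goldman form, compare \cite{FG}.

\begin{Proposition}\label{propLog}
For every morphism $V\to R$, the form $\omega_V$ and its powers are logarithmic.
\end{Proposition}

\begin{proof}
Let $K=\C(V)$. The form $\omega_V$ is the value of $c$ on $\rho_*[\Sigma]\in H_2({\rm SL}_\infty(K),\mathbb Z)=K_2(K)$. This group is generated by Steinberg symbols, see \cite{Milnor}. The symbol $\{f,f'\}$ is, up to sign, the class of the cycle $[\gamma|\gamma']-[\gamma'|\gamma]$ with $\gamma={\rm diag}(f,f^{-1},1)$ and $\gamma'={\rm diag}(f',1,f'^{-1})$. On this cycle $c$ takes the value $2\dlog f\wedge\dlog f'$.
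\end{proof}

The following is known in many cases, see \cite{BS}. We give a uniform argument.

\begin{Proposition}\label{propCanonical}
The form $\Omega$ is regular on every resolution $\widehat X\to X$, and vanishes nowhere on the smooth locus of $X$.
\end{Proposition}

\begin{proof}
Let $P\subseteq\widehat X$ be a prime divisor. The projection $R\times_{R/\!\!/G}\widehat X\to\widehat X$ is a good quotient, so it maps closed $G$-stable sets to closed sets. Hence the component which dominates $\widehat X$ surjects onto it, and contains a divisor dominating $P$. Normalise this component, cut it by general hypersurfaces and remove the singular locus. We get a smooth variety $V$ with a morphism to $R$, generically finite over $\widehat X$, and a divisor $P'\subseteq V$ above $P$. Since $\omega_V^m$ is regular, \eqref{eqHurwitz} gives $\ord_P\Omega\geq0$.

The $m$-th power of the Poisson bivector is regular on the smooth locus of $X$, and its pairing with $\Omega$ is a non-zero constant. This proves the second claim.
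\end{proof}

\section{The chart}
In this section we construct a torus which covers $X$, and we compute the skeleton of $X$. We first work on the framed surface of genus $h$, then we glue the last handle, and finally we take invariants under $G$ and under $W$.

\subsection{An open torus in the framed variety}
We will use three elementary properties of varieties isomorphic to a torus. Their Picard group is trivial, so a torsor under a torus over such a variety is again isomorphic to a torus. Their units are monomials, so a morphism between two of them is a homomorphism followed by a translation. For the same reason, a connected group can only act on them by translations.

\begin{Proposition}\label{propU}
There is an open subset $U\subseteq G^{2h}$, isomorphic to a torus and stable under conjugation by $T$, such that $\mu(U)\subseteq N_+T^{\rm sc}N_-$.
\end{Proposition}

\begin{proof}
To a flag $f_0$ and a pair $(A,B)\in G^2$ we attach the flags
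\[
f_1=BA^{-1}B^{-1}f_0,\qquad f_2=A^{-1}B^{-1}f_0,\qquad f_3=B^{-1}f_0,\qquad f_4=[A,B]f_0 .
\]
These four equations are equivalent to
\begin{equation}\label{eqPairing}
B\cdot(f_3,f_2)=(f_0,f_1),\qquad A\cdot(f_2,f_1)=(f_3,f_4).
\end{equation}
The group $G$ is transitive on pairs of opposite flags, with stabiliser $T$. So if $f_0,\dots,f_4$ are given and consecutive ones are opposite, the solutions $(A,B)$ of \eqref{eqPairing} form a $T^2$-torsor.

Start from $f_0=F_-$ and apply this successively to $(A_1,B_1),\dots,(A_h,B_h)$. We obtain flags $f_0,\dots,f_{4h}$ with $f_{4h}=\mu(z)F_-$. The open subset of $G^{2h}$ where consecutive flags are opposite is a $T^{2h}$-torsor over the variety of all such sequences of flags.

Fix a reduced word for the longest element of $W$. Two opposite flags are joined by a unique gallery of this type, that is, a sequence of flags whose successive relative positions are the simple reflections of the word. Our sequences are therefore the same as the galleries starting at $F_-$ whose type is this word repeated $4h$ times. Let $\mathcal G$ be the open set of galleries all of whose flags are opposite to $F_+$, and let $U\subseteq G^{2h}$ be its preimage.

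Suppose that a gallery has been chosen up to a flag $f$ opposite to $F_+$. The next flag lies on a projective line through $f$. It must avoid two distinct points of this line, namely $f$ and the unique flag which is not opposite to $F_+$. Hence $\mathcal G$ is an iterated $\Gm$-torsor, and $U$ is isomorphic to a torus. It is stable under $T$ because $T$ fixes $F_\pm$. Finally $\mu(z)F_-$ is opposite to $F_+$ for $z\in U$, which means that $\mu(z)\in N_+T^{\rm sc}N_-$.
\end{proof}

\begin{Definition}
We set $Z:=\mu^{-1}(N_+N_-)\subseteq G^{2h}$. For $z\in Z$ we write $\mu(z)=u_+u_-$ with $u_\pm\in N_\pm$.
\end{Definition}

Let $\mu_0\colon U\to T^{\rm sc}$ be the middle factor of $\mu$. It is dominant because $\mu$ is surjective. Being a morphism of tori, it is then surjective. So $Z\cap U=\mu_0^{-1}(1)$ is a non-empty finite union of cosets of a subtorus.

\subsection{Gluing the last handle}

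\begin{Definition}
Let $(a,z,t)\in\Treg\times Z\times T$. There are unique $n_\pm\in N_\pm$, depending regularly on $(a,z)$, such that
\[
u_+a=n_+an_+^{-1},\qquad a^{-1}u_-=n_-a^{-1}n_-^{-1}.
\]
We set $A=u_+a$ and $B=n_-tn_+^{-1}$. Then $BA^{-1}B^{-1}=a^{-1}u_-$, so $[A,B]=u_+u_-=\mu(z)$. This identity holds in $\Gsc$, as one sees by lifting $a$ and $t$ modulo the centre. We obtain a morphism
\[
\Phi\colon\ \Treg\times Z\times T\to R,\qquad (a,z,t)\mapsto(A,B,z).
\]
\end{Definition}

Let $\widetilde R$ be the variety of points $(A,B,z)\in R$ together with an element $a\in\Treg$ conjugate to $A$. It is an \'etale Galois cover of a dense open subset of $R$, with group $W$. For such a point write $A=\kappa a\kappa^{-1}$, where the coset $\kappa T$ is unique. Let $\widetilde R^\circ$ be the open set where the two flags
\begin{equation}\label{eqFlags}
\kappa F_+\qquad\text{and}\qquad B\kappa F_-
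\end{equation}
are opposite.

\begin{Proposition}\label{propGluing}
The map $\Phi$ induces an isomorphism $G\times^T(\Treg\times Z\times T)\simeq\widetilde R^\circ$, where $T$ acts by conjugation on $Z$ only. Every irreducible component of $Z$ dominates $N_+\times N_-$.
\end{Proposition}

\begin{proof}
The flags \eqref{eqFlags} define an equivariant morphism $\widetilde R^\circ\to G/T$. Consider its fibre over $(F_+,F_-)$. There we may take $\kappa=n_+\in N_+$, and then $Bn_+=n_-t$ for unique $n_-\in N_-$ and $t\in T$. Thus $A=n_+an_+^{-1}$ is of the form $u_+a$, and $BA^{-1}B^{-1}=n_-a^{-1}n_-^{-1}$ is of the form $a^{-1}u_-$. So $z\in Z$ and the point is $\Phi(a,z,t)$. This identifies the fibre with $\Treg\times Z\times T$, and conjugation by $T$ fixes $a$ and $t$.

Every component of $\widetilde R^\circ$ dominates $R$, hence dominates $G^2$. The map to $G^2$ factors through $G\times^T(T\times N_+\times N_-\times T)$, which is irreducible of dimension $2\dim G$. The second claim follows.
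\end{proof}

We now compute the action of a simple reflection $s$, with root $\alpha$. Consider the root homomorphism ${\rm SL}_2\to\Gsc$. For $z\in Z$ one can write uniquely
\[
\mu(z)=u'_+\,\delta\,u'_-,\qquad
\delta=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}
=\begin{pmatrix}1+xy&x\\y&1\end{pmatrix},
\]
where $u'_\pm$ lie in the unipotent radicals of the two opposite minimal parabolic subgroups attached to $\alpha$. By Proposition~\ref{propGluing}, $xy$ is non-constant on each component of $Z$. Hence $\delta$ has distinct eigenvalues $\lambda^{\pm1}$ for generic $z$, and $xy=(\lambda-1)^2/\lambda$.

\begin{Definition}\label{defFlow}
Given $z$ and a choice of $\lambda\neq\pm1$, let $k_c\in{\rm SL}_2$, for $c\in\Gm$, act by $c^{\pm1}$ on the $\lambda^{\pm1}$-eigenline of $\delta$. We set
\[
c*z:=k_c^{-1}\,z\,k_c .
\]
\end{Definition}

The element $k_c$ commutes with $\delta$ and normalises the two unipotent radicals. So $c*z$ lies in $Z$ for \emph{every} $c$, and has the same $\delta$ as $z$. We thus get a $\Gm$-action on pairs $(z,\lambda)$, which commutes with $T$. Note that $k_{-1}$ lies in $T$.

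\begin{Proposition}\label{propReflection}
Let $\ell=\alpha(a)$. At a generic point of any component of $\widetilde R^\circ$, and up to conjugation, $s$ maps $(a,z,t)$ to $(s(a),c*z,t')$ for some $t'\in T$, where
\[
c^2=\eta:=\frac{\ell-\lambda}{1-\ell\lambda}.
\]
\end{Proposition}

\begin{proof}
The reflection keeps $(A,B,z)$ and replaces the flags \eqref{eqFlags} by $n_+sF_+$ and $n_-sF_-$. They lie on the lines ${\rm SL}_2\cdot F_+$ and ${\rm SL}_2\cdot F_-$. Identify both lines equivariantly with $\mathbb P^1$, so that $F_+=[1:0]$ and $F_-=[0:1]$. The element $u_+a$ acts on the first line, and $a^{-1}u_-$ on the second, by
\[
\begin{pmatrix}\ell&x\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\ell^{-1}&0\\y&1\end{pmatrix}.
\]
The new flags are the other fixed points of these maps, namely $[x:1-\ell]$ and $[1-\ell:\ell y]$. They are the images of $F_+$ and $F_-$ under
\[
k=\begin{pmatrix}xy&(1-\ell)x\\(1-\ell)y&\ell xy\end{pmatrix}=\ell xy\cdot{\rm Id}+(1-\ell)(\delta-{\rm Id}).
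\]
This matrix commutes with $\delta$. Its eigenvalues on the $\lambda$- and $\lambda^{-1}$-eigenlines are
\[
\frac{(\lambda-1)(\lambda-\ell)}{\lambda}\qquad\text{and}\qquad\frac{(1-\lambda)(1-\ell\lambda)}{\lambda}.
\]
They are generically non-zero, with ratio $\eta$. So $k$ is proportional to $k_c$ with $c^2=\eta$. Conjugating by $k_c^{-1}$ brings the new flags back to $(F_+,F_-)$ and turns $z$ into $c*z$.
\end{proof}

\begin{Corollary}\label{corIrr}
The varieties $\widetilde R$ and $Z$ are irreducible.
\end{Corollary}

\begin{proof}
A generic point $z$ of a component of $Z$ lies on no other component, so the irreducible curve $\Gm*z$ stays in that component. By Proposition~\ref{propReflection}, every simple reflection then preserves each component of $\widetilde R$ which meets $\widetilde R^\circ$. There is such a component since $Z\neq\varnothing$, and $W$ is transitive on components since $R$ is irreducible. So $\widetilde R$ is irreducible. As $T$ is connected, Proposition~\ref{propGluing} shows that $Z$ is irreducible too.
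\end{proof}

\subsection{Taking invariants}
By Corollary~\ref{corIrr}, $Z\cap U$ is a torus and is dense in $Z$. The group $T$ acts on it by translations through a subtorus. We choose a complementary subtorus $S\subseteq Z\cap U$, so that $\C(Z)^T=\C(S)$. The restriction of $\Phi$ to the smooth variety $\Treg\times S\times T$ dominates $R/\!\!/G$, and thus lifts to a morphism
\[
\phi\colon\ \Treg\times S\times T\to X .
\]

\begin{Theorem}\label{thmChart}
The extension $\C(T\times S\times T)/\C(X)$ is Galois with group $W$, and $\phi^*\Omega$ is a non-zero constant multiple of $\vol_T(a)\wedge\vol_S\wedge\vol_T(t)$. An element $w\in W$ acts by
\begin{equation}\label{eqW}
(a,z,t)\mapsto\big(w(a),\ \varphi_w(a,z),\ w(t)\,\psi_w(a,z)\big)
\end{equation}
for some rational maps $\varphi_w\colon T\times S\dashrightarrow S$ and $\psi_w\colon T\times S\dashrightarrow T$.
\end{Theorem}

\begin{proof}
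One has $\C(\widetilde R)^G=\C(T\times S\times T)$ by Proposition~\ref{propGluing}, and $\C(R)^G=\C(X)$ by Proposition~\ref{propFacts}(2). The group $W$ acts faithfully on the first field, and its fixed field is the second. In particular $\dim S=2m-2r$.

An element $\tau\in T$ acts on $\widetilde R$ by $B\mapsto B\kappa\tau\kappa^{-1}$. In the chart this is $t\mapsto t\tau$. Conjugating this action by $w$ replaces $\tau$ by $w(\tau)$, which gives \eqref{eqW}.

This action of $T$ is the twist flow along the curve of holonomy $A$. By Goldman's theorem \cite{Goldman86}, its Hamiltonians are the class functions of $A$. More precisely, write $\omega$ for its pullback to the chart. Its contraction with the vector field of $\xi\in\operatorname{Lie}T$ is a fixed non-zero multiple of $(\xi,a^{-1}da)$, where $(\ ,\ )$ is the trace form. Contracting $\omega^m$ with a basis $\xi_1,\dots,\xi_r$ gives
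\[
\iota_{\xi_1}\cdots\iota_{\xi_r}\,\omega^m=\text{const}\cdot\vol_T(a)\wedge\omega^{m-r}.
\]
So the ratio of $\phi^*\Omega$ to $\vol_T(a)\wedge\vol_S\wedge\vol_T(t)$ is a constant multiple of the coefficient of $\vol_S$ in $\omega^{m-r}$. By Proposition~\ref{propLog} and \eqref{eqKunneth}, this coefficient is a logarithmic $0$-form on $\Treg$, hence a constant. The ratio is non-zero because $\phi$ is dominant.
\end{proof}

\begin{Proposition}\label{propFlowVolume}
For each simple root, the action of Definition~$\ref{defFlow}$ induces a $\Gm$-action on the field $\C(S)(\lambda)$ which preserves $\vol_S$.
\end{Proposition}

\begin{proof}
The action descends because it commutes with $T$. Let $S'$ be a smooth model of $\C(S)(\lambda)$ mapping to $S$, on which $\lambda$ is regular and different from $\pm1$. The formula
\[
(c,a,z,t)\mapsto\Phi(a,c*z,t)
\]
defines a morphism $\Gm\times\Treg\times S'\times T\to R$, because $\Phi$ is regular on all of $\Treg\times Z\times T$. By Proposition~\ref{propLog} and \eqref{eqKunneth}, the pullback of $\Omega$ to the slice over $c$ does not depend on $c$. By Theorem~\ref{thmChart}, this pullback is a fixed multiple of $\vol_T(a)\wedge c^*\vol_S\wedge\vol_T(t)$.
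\end{proof}

\subsection{The skeleton}
Let $\tf$ and $\sfr$ be the spaces of real cocharacters of $T$ and $S$. The group $W$ preserves $\phi^*\Omega$. By \eqref{eqW} it therefore acts birationally on $T\times S$ and preserves $\vol_T\wedge\vol_S$ up to sign. By Example~\ref{exTorus} it acts on $\tf\times\sfr\times\tf$ and on $\tf\times\sfr$, by homeomorphisms commuting with scaling. These actions need not be linear, but they cover the standard action on the first factor $\tf$.

\begin{Proposition}\label{propWall}
A simple reflection $s$, with root $\alpha$, fixes every point $(\xi,\sigma)\in\tf\times\sfr$ such that $\langle\alpha,\xi\rangle=0$.
\end{Proposition}

\begin{proof}
By continuity we may assume that the point is rational. Extend it to a polar valuation $v$ of $K=\C(T\times S)(\lambda)$. Then $v(\ell)=0$. The torus $T\times\Gm$ acts on $K$, by translation of $a$ and by Definition~\ref{defFlow}. It preserves $\vol_T\wedge\vol_S$ by Proposition~\ref{propFlowVolume}, so Proposition~\ref{propInvariant} applies.

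The function $\lambda$ is invariant and $\ell$ has non-zero weight. Hence
\[
v(\ell-\lambda)=\min(0,v(\lambda))=v(1-\ell\lambda),\qquad\text{so}\qquad v(\eta)=0 .
\]
By Proposition~\ref{propReflection}, $s$ lifts to an automorphism of $K$ fixing $\lambda$. Every semi-invariant is of the form $\chi(a)f$, where $\chi$ is a character of $T$ and $f\in\C(S)(\lambda)$ is a semi-invariant of $\Gm$. The weight of $f$ is an even integer $2j$, because $k_{-1}\in T$. Then
\[
s^*(\chi f)=\ell^{-\langle\chi,\alpha^\vee\rangle}\,\eta^{j}\,\chi f .
\]
So the polar valuations $v$ and $v\circ s^*$ agree on semi-invariants, and they are equal.
\end{proof}

\begin{Theorem}\label{thmSkeleton}
The action of $W$ on $\tf\times\sfr\times\tf$ is conjugate, by a homeomorphism commuting with scaling, to the linear action $(\xi,\sigma,\tau)\mapsto(w\xi,\sigma,w\tau)$. The link of $\Skel(\C(X),\Omega)$ is homeomorphic to $S^{d-1}$.
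\end{Theorem}

\begin{proof}
We straighten the action in two steps and then pass to the quotient.

\medskip\noindent
\textbf{Step 1} (twists). Let $p$ and $\tau$ be the projections of $\tf\times\sfr\times\tf$ onto $\tf\times\sfr$ and onto the last factor. By \eqref{eqW}, the difference $\tau(w\cdot v)-w\tau(v)$ is a continuous function of $p(v)$. The average
\[
\tau'(v):=\frac1{|W|}\sum_{w\in W}w^{-1}\tau(w\cdot v)
\]
is $W$-equivariant and differs from $\tau(v)$ by a continuous function of $p(v)$. So $(p,\tau')$ is an equivariant homeomorphism onto the product of $\tf\times\sfr$ with the standard representation $\tf$.

\medskip\noindent
\textbf{Step 2} (eigenvalues). For $\xi$ dominant, set
\[
\Psi(w\xi,\sigma):=w\cdot(\xi,\sigma).
\]
The stabiliser of $\xi$ is generated by the simple reflections which fix it, so $\Psi$ is well defined by Proposition~\ref{propWall}. It covers the identity of $\tf$, and it is a homeomorphism over each closed Weyl chamber. Hence it is a homeomorphism of $\tf\times\sfr$. By construction it carries the linear action to the given one. This proves the first claim.

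\medskip\noindent
\textbf{Step 3} (quotient). Restrict valuations to $\C(X)$. By \eqref{eqHurwitz}, this gives a continuous map from the sphere of $\tf\times\sfr\times\tf$ to the link of $\Skel(\C(X),\Omega)$, whose image contains the classes of all non-trivial polar valuations. The image is compact, so the map is surjective. Its fibres are the $W$-orbits, because a Galois group is transitive on the extensions of a valuation. The link is thus homeomorphic to the link of the cone
\[
\sfr\times(\tf\oplus\tf)/W=\sfr\times(\tf\otimes\C)/W .
\]
By Chevalley's theorem, homogeneous basic invariants give a homeomorphism $(\tf\otimes\C)/W\simeq\C^r$. The cone is therefore $\R^{d-2r}\times\C^r$, on which $\R_{>0}$ acts linearly with positive weights. Its link is $S^{d-1}$.
\end{proof}

\section{Compactifications}
It remains to show that the skeleton sees the whole boundary of $X$. We first prove that it detects the growth of regular functions. We then use the minimal model program to contract the boundary divisors along which $\Omega$ has no pole.

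\subsection{Bounded functions}

\begin{Proposition}\label{propBounded}
Let $f\in\Oc(X)$ be non-zero, with $v(f)\geq0$ for every polar valuation $v$. Then $f$ is constant.
\end{Proposition}

\begin{proof}
The function $\phi^*f$ is a Laurent polynomial on $S\times T$ with coefficients in $\Oc(\Treg)$. The rational points of $\{0\}\times\sfr\times\tf$ restrict to polar valuations of $\C(X)$, so they are non-negative on $\phi^*f$. Hence no non-trivial character of $S\times T$ occurs, and $\phi^*f$ depends only on $a$. In other words, $f$ is generically a function of the conjugacy class of $A$.

The equation of $R$ can also be written
\[
[B_1,A_1]=\zeta\,[B,A]\,[A_h,B_h]\cdots[A_2,B_2].
\]
This is a cyclic permutation of the handles of $\Sigma$, and it preserves $\omega$. The same argument shows that $f$ is generically a function of the conjugacy class of $B_1$. So $\phi^*f$ depends only on $z$. Since $a$ and $z$ are independent coordinates, $f$ is constant.
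\end{proof}

\subsection{The minimal model}
We use the following two results.

\begin{Theorem}[{\cite[Corollaries~1.4.2 and~3.9.2]{BCHM}}]\label{thmBCHM}
Let $(Y,\Delta)$ be a $\Q$-factorial klt pair, projective over a base. Suppose that, over this base, $\Delta$ is big and $K_Y+\Delta$ is pseudo-effective. Let $C\geq0$ be such that $(Y,\Delta+C)$ is klt and $K_Y+\Delta+C$ is relatively nef. Then the minimal model program with scaling of $C$ terminates. On the final model the transform of $K_Y+\Delta$ is relatively semiample.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem~19 and Corollary~22]{dFKX}}]\label{thmCollapse}
Let $(Y,D)$ be a $\Q$-factorial dlt pair with $D$ reduced. Let $(Y^+,D^+)$ be obtained by the divisorial contraction or the flip of a $(K_Y+D)$-negative extremal ray. Then $\Dc(D)$ collapses onto $\Dc(D^+)$ in each of the following cases:
\begin{enumerate}
\item[$(1)$] some component of $D$ is positive on the ray;
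\item[$(2)$] the step is relative to a base, over which some effective divisor with support $D$ is numerically trivial.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thmMain}
Let $X$ be a character variety of genus $g\geq2$, as in Definition~$\ref{defX}$, and $d=\dim_\C X$.
\begin{enumerate}
\item[$(1)$] The boundary complex of $X$ is homotopy equivalent to $S^{d-1}$.
\item[$(2)$] There is a projective log canonical pair $(\overline X,\overline D)$ with $\overline D$ reduced, $\overline X\smallsetminus\overline D=X$ and $K_{\overline X}+\overline D\sim0$.
\item[$(3)$] If $X$ is smooth, there is such a pair which is dlt. The dual complex of any dlt pair as in $(2)$ is homeomorphic to $S^{d-1}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
As $X$ is affine and normal, it is the complement of an effective ample Cartier divisor in a normal projective variety $X_0$. Let $Y\to X_0$ be a projective log resolution which is an isomorphism over the smooth locus of $X$. Let $H$ be the pullback of the ample divisor and $D$ its support. Then $\Dc(D)$ is the boundary complex of $X$.

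By Theorem~\ref{thmChart} and \eqref{eqHurwitz}, $\Omega$ has at most a simple pole along every divisor on every model. By Proposition~\ref{propCanonical} it has no pole outside $D$. So
\[
E:=\divi\Omega+D\ \sim\ K_Y+D
\]
is effective. Its components outside $D$ are exceptional over $X$, again by Proposition~\ref{propCanonical}.

The divisor $H$ is big and semiample. Take a general effective $H^\flat\sim_\Q H$ and a small rational $\epsilon>0$, and set $\Delta=D-\epsilon H+\epsilon H^\flat$. Then $(Y,\Delta)$ is klt, $\Delta$ is big and $\Delta\sim_\Q D$. So Theorem~\ref{thmBCHM} applies to the programs below. Their steps are also steps for $K_Y+D$, and they preserve the dlt property of $(Y,D)$.

\medskip\noindent
\textbf{Step 1} (relative program). Run the program over $X_0$ with scaling of an ample divisor. We get a model $Y_1$, with transforms $D_1$, $H_1$, $E_1$. As $H$ is pulled back from $X_0$, Theorem~\ref{thmCollapse}(2) shows that $\Dc(D)$ collapses onto $\Dc(D_1)$.

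The open set $X_1=Y_1\smallsetminus D_1$ is proper and birational over $X$, so $\Oc(X_1)=\Oc(X)$. If $X$ is smooth then $X_1=X$. On $X_1$ the divisor $E_1$ is effective, exceptional and nef over $X$. It vanishes there by the negativity lemma. Hence $E_1$ is supported on $D_1$.

\medskip\noindent
\textbf{Step 2} (absolute program). By the cone theorem, each $E_1$-negative extremal ray contains a curve on which $E_1$ has degree at least $-2d$. This curve is not contracted over $X_0$, so $H_1$ has degree at least $1$ on it. Thus $E_1+2dH_1$ is nef. Run the program over a point, with scaling of a general effective divisor $\Q$-linearly equivalent to $2dH_1$. We get a model $Y_2$, with transforms $D_2$, $H_2$, $E_2$, where $E_2$ is semiample.

At each step, the transform of $E$ is negative on the ray, and the transform of $E+\nu H$ is zero on it for some $\nu>0$. So the transform of $H$ is positive on the ray, and so is some component of the boundary. By Theorem~\ref{thmCollapse}(1), $\Dc(D_1)$ collapses onto $\Dc(D_2)$.

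These steps do not affect $X_1$. Indeed, contracted curves are negative for $E$ and flipped curves are negative for $H$, so both lie in the boundary. The image of a contracted divisor also lies in the new boundary, since every contracted curve meets a component of the boundary which is positive on the ray. Hence $Y_2\smallsetminus D_2=X_1$.

\medskip\noindent
\textbf{Step 3} (vanishing of $E_2$). Let $f$ be a non-zero rational function with $\divi f+jE_2\geq0$ for some $j\geq1$. Then $f\in\Oc(X_1)=\Oc(X)$. Let $P$ be a prime divisor on some model, with $\ord_P\Omega=-1$. Its log discrepancy for the pair $(Y_2,D_2)$ is
\[
\ord_P\Omega+1-\ord_PE_2=-\ord_PE_2 .
\]
This number is non-negative and $E_2$ is effective, so $\ord_PE_2=0$ and $\ord_Pf\geq0$. By Proposition~\ref{propBounded}, $f$ is constant. Thus no multiple of $E_2$ moves. Being effective and semiample, $E_2$ is zero, that is
\[
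\divi\Omega=-D_2\quad\text{on }Y_2 .
\]
By Proposition~\ref{propDlt} and Theorem~\ref{thmSkeleton}, $\Dc(D_2)$ is homeomorphic to $S^{d-1}$. Together with Steps~1 and~2, this proves (1) and the first part of (3).

\medskip\noindent
\textbf{Step 4} (compactifying $X$ itself). The divisor $E_2+\nu H_2$ is nef for the last positive scaling number $\nu$ of Step~2, or for $\nu=2d$ if there was no step. So $H_2$ is nef and big. It is semiample by the base point free theorem, applied to the klt pair given by the transform of $\Delta$. Let $Y_2\to\overline X$ be the birational contraction it defines, and $\overline D$ the image of $D_2$. The complement of $\overline D$ is affine, with ring of functions $\Oc(Y_2\smallsetminus D_2)=\Oc(X)$. So it is $X$. On $\overline X$ one has $\divi\Omega=-\overline D$, and the pair is log canonical since $\Omega$ has at most simple poles on every model. This proves (2).

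\medskip\noindent
\textbf{Step 5} (other models). Consider any dlt pair $(\overline X,\overline D)$ as in (2). There is a form $f\Omega$ with divisor $-\overline D$, and $f$ is a unit on $X$ by Proposition~\ref{propCanonical}. If $\ord_P\Omega=-1$, the log discrepancy of $P$ is $\ord_Pf$, which is therefore non-negative. By Proposition~\ref{propBounded}, $f$ is constant. Proposition~\ref{propDlt} and Theorem~\ref{thmSkeleton} now give the second part of (3).
\end{proof}

\begin{Remark}
The skeleton depends only on $X$ and $\Omega$, and not on the chart. So the mapping class group acts on its link. For every $G$ one obtains a sphere with an action of the mapping class group, which is an analogue of Thurston's sphere of projective measured laminations. For $G={\rm SL}_2$ the factor $(\tf\oplus\tf)/W=\R^2/\pm1$ has the form of the pair of Dehn--Thurston coordinates along a curve. The stable twisting behaviour along the walls, Proposition~\ref{propWall}, is what makes this picture persist in higher rank.
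\end{Remark}

\begin{Remark}
Non-abelian Hodge theory gives a second map from a neighbourhood of infinity in $X$ to $S^{d-1}$, through the Hitchin base. The full geometric $P=W$ conjecture predicts that it agrees up to homotopy with the map to the boundary complex. Theorem~\ref{thmMain} identifies the homotopy types of the two targets. Our arguments are algebraic and do not compare the two maps.
\end{Remark}

\end{document}
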